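# Minimum Vertex Cover in General Graphs: No Approximation Scheme in Multi-Pass Streams or CONGEST

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider minimum vertex cover in models that limit communication but not computation. On bipartite graphs, a $(1+\varepsilon)$-approximation can be found in $\mathrm{poly}(\log n,1/\varepsilon)$ semi-streaming passes or CONGEST rounds. Whether general graphs admit such schemes has been open.

We prove that they do not. For some constant $\varepsilon_0>0$, two parties that split the edges must exchange $n^{1+\Omega(1/\log\log n)}$ bits to obtain a $(1+\varepsilon_0)$-approximation, however many messages they use. The same instances require $n^{\Omega(1/\log\log n)}$ semi-streaming passes and $n^{\Omega(1/\log\log n)}$ CONGEST rounds. At a constant ratio, the previous lower bounds were a constant number of passes and $\Omega(\log n)$ rounds. For a suitable $\varepsilon=n^{-o(1)}$, our communication bound rises to $n^{2-o(1)}$, which is nearly optimal.

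We also give an algorithm whose cost is governed by the density of Ruzsa–Szemerédi graphs. It shows that a substantially larger communication bound at constant $\varepsilon$ would require denser such graphs than are known.

## 1 Introduction

In the *minimum vertex cover* problem, the input is an $n$-vertex graph $G$, and we want a smallest set of vertices that touches every edge. We study three models in which no one sees all of $G$.

- In the *two-party* model, Alice and Bob each hold some of the edges and may exchange any number of messages.
- In the *streaming* model, an algorithm with $s$ bits of memory makes $p$ passes over the edges, in an adversarial order. It is *semi-streaming* if $s=n\cdot\mathrm{polylog}\,n$.
- In *CONGEST*, the vertices are processors. In each round they send $O(\log n)$ bits to each neighbor, and at the end each declares whether it is in the cover.

Local computation is free in all three, so NP-hardness is no obstacle.

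Several results suggest that ratio $1+\varepsilon$ might be cheap. Bipartite graphs have approximation schemes with $O(\log n/\varepsilon)$ semi-streaming passes [Ass24] and with $\mathrm{poly}(\log n,1/\varepsilon)$ CONGEST rounds [FK20]. General graphs have a scheme with polylogarithmically many rounds if messages may be arbitrarily long [GKM17].

Moreover, Derakhshan, Durvasula and Haghtalab [DDH23] showed that unbounded computation can beat ratio $2$ on general graphs while seeing very few edges. Their $(3/2+\varepsilon)$-approximation for stochastic vertex cover was turned into a one-way protocol with $O(n)$ bits by Derakhshan, Ghasemi and Rajaraman [DGR25]. With one message of near-linear length, $3/2$ is optimal [DGR25], but the hard instances become easy once Bob may reply. In the stochastic problem with independent edges, the ratio has since been brought down to $1+\varepsilon$ [BGP+26].

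**Question 1.** *Can minimum vertex cover in general graphs be approximated within $1+\varepsilon$, for every fixed $\varepsilon>0$, with $n\cdot\mathrm{polylog}\,n$ communication? With polylogarithmically many semi-streaming passes, or CONGEST rounds?*

The answer is no in all three models. Throughout, algorithms may be randomized and must succeed with probability $2/3$. We prove the following in Section 5.

**Theorem 1.1 (Lower bound).** *There is a constant $\varepsilon_0>0$ such that a $(1+\varepsilon_0)$-approximation of minimum vertex cover in unweighted $n$-vertex graphs requires*

1. *$n^{1+\Omega(1/\log\log n)}$ bits of two-party communication;*
2. *$p\cdot s\ge n^{1+\Omega(1/\log\log n)}$ in the streaming model;*
3. *$n^{\Omega(1/\log\log n)}$ CONGEST rounds, even on graphs of diameter two.*

*The first two bounds hold even for estimating the size of the cover.*

If an approximation scheme must depend polynomially on $1/\varepsilon$, then it can do little better than sending the entire graph. Section 6 proves this.

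**Theorem 1.2.** *There is a constant $C$ such that, for $\varepsilon=2^{-C\sqrt{\log n}}$, a $(1+\varepsilon)$-approximation requires $n^2/2^{O(\sqrt{\log n})}$ bits of communication. The same bound holds for $p\cdot s$, and $n/2^{O(\sqrt{\log n})}$ rounds are needed in CONGEST.*

The exponent in Theorem 1.1 comes from Ruzsa–Szemerédi graphs. Let $\mathrm{RS}(n,\gamma)$ be the largest number of induced matchings of relative size $\gamma$ into which a graph on at most $n$ vertices can be decomposed (Definition 2.1). For small constant $\gamma$, the best construction we know of gives $n^{\Omega(1/\log\log n)}$ [FLN+02]. Section 7 shows that this quantity has to appear.

**Theorem 1.3 (Upper bound).** *Let $\varepsilon\in(0,1)$ and $t=\mathrm{RS}(n,\varepsilon^2/64)$. With probability $1-o(1)$, a $(1+\varepsilon)$-approximate vertex cover can be found with $O(nt\log n)$ bits of communication. It can also be found in $O(t\log n)$ passes with $O(nt\log n)$ bits of memory.*

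Thus, improving part 1 or 2 of Theorem 1.1 to $n^{1+\omega(1/\log\log n)}$ would yield denser Ruzsa–Szemerédi graphs than those of [FLN+02]. We make no tightness claim for CONGEST. The constant $\varepsilon_0$ is inherited from a PCP theorem and is small, and we do not determine the best ratio achievable with near-linear communication.

**Earlier Lower Bounds.** Exact vertex cover needs $\Omega(n^2/\log^2n)$ CONGEST rounds [CKP17]. Approximating maximum independent set is also hard, both in streams [HSSW12] and in CONGEST [BCD+19, EGK20]. These reductions change the size of the cover by a vanishing fraction, so they exclude no constant ratio. To our knowledge, the best CONGEST bound for a constant ratio was the $\Omega(\log n)$ locality bound of Göös and Suomela [GS14].

In streams, the closest results concern matchings. Greedy is optimal in one pass [AJX26]. A $(1-\varepsilon)$-approximation needs $\Omega(\log(1/\varepsilon))$ passes, as shown conditionally by Assadi and Sundaresan [AS23] and unconditionally by Liu, Naidu, Nguyen and Sundaresan [LNNS26]. Bounds of this kind cannot grow with $n$, because $O(1/\varepsilon^2)$ passes suffice for bipartite matching [ALT21]. We know of no earlier super-constant pass bound for vertex cover at a constant ratio.

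**Construction Overview.** Our upper bound adapts the algorithm of [DDH23], and our hard instance resembles their tight example. Their algorithm *hallucinates* a random subgraph, commits to a minimum vertex cover of it, and then handles the edges left uncovered. Their tight example, which builds on [GKK12, AKL16], hides one important induced matching among many in a Ruzsa–Szemerédi graph. Additional exterior edges select the important matching.

With interaction, one can hallucinate repeatedly. We show that this reaches ratio $1+\varepsilon$ unless it keeps meeting *new* induced matchings. That proves Theorem 1.3. For an interactive lower bound, the input cannot select one matching. Every matching must remain a candidate, and the choice must be left to the optimal cover.

We therefore let Alice and Bob each store a table in a Ruzsa–Szemerédi graph, with one long row per induced matching. An independent set can spell out any row, but it cannot misreport a row without losing many vertices. We add a fixed gadget of near-linear size, built from a PCP of proximity. The gadget rewards an independent set for spelling out the same row of both tables and finding a common $1$. Approximating the optimum then solves set disjointness on the entire tables, which are much larger than the vertex set.

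Some ingredients come from elsewhere. Dell and van Melkebeek [DvM14] pack many instances into one graph and let the optimum choose among them, in kernel lower bounds for exact vertex cover. Abboud, Rubinstein and Williams [ARW17] combine PCPs with set disjointness for a different purpose. Our passage from formulas to graphs is the usual conflict graph [FGL+96].

Theorem 1.3 uses weight doubling as in [Cla95, Ass24]. Related upper bounds in terms of Ruzsa–Szemerédi graphs appear in [GKK12, ABKL23, FLL+23], so the main contributions here are Theorems 1.1 and 1.2.

## 2 Notation

We write $\tau(G)$ for the size of a minimum vertex cover of $G$, and $\mathrm{MVC}(G)$ for one such cover. The subgraph induced by a vertex set $J$ is $G[J]$, and $V(M)$ is the set of endpoints of a matching $M$. Logarithms have base two. Circuits are Boolean with fan-in two, and their size includes their inputs. Two bit strings *intersect* if they have a $1$ in a common position.

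**Definition 2.1.** A *$(\nu,r,t)$-RS graph* has $\nu$ vertices, and its edges are partitioned into matchings $M_0,\dots,M_{t-1}$ of $r$ edges each. For $b\ne a$, no edge of $M_b$ may have both endpoints in $V(M_a)$. We number the edges of $M_a$ as $e_{a,1},\dots,e_{a,r}$. Finally, $\mathrm{RS}(n,\gamma)$ is the largest $t$ for which such a graph exists with $\nu\le n$ and $r\ge\gamma\nu$.

Our reduction uses three published results.

**Fact 2.2 (Disjointness [KS92, Raz92]).** *Deciding with error at most $1/3$ whether Alice's and Bob's strings intersect requires communication linear in their length, with any number of messages.*

**Fact 2.3 (Codes [Spi96]).** *There is a constant $\delta>0$ such that every sufficiently large $r$ admits a map $\mathrm{Enc}:\{0,1\}^k\to\{0,1\}^r$, with $\Omega(r)\le k\le r$, computed by a circuit of size $O(r)$. For all $x\ne x'$, at least $\delta r$ positions $i$ have $\mathrm{Enc}(x)_i=1$ and $\mathrm{Enc}(x')_i=0$.*

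Spielman's codes have constant rate, constant relative distance and linear-size encoders. To obtain the one-sided distance above, take such a code of length between $\Omega(r)$ and $r/2$. Follow each bit by its complement, and pad with zeros.

**Fact 2.4 (Short PCPs of proximity; [Din07, Section 9], building on [BS08]).** *There is a constant $\beta\in(0,1]$ with the following property. For every satisfiable circuit $\Phi$ of size $S$, there is a 3-CNF formula $\varphi$ with at most $S\cdot\mathrm{polylog}\,S$ clauses, over the inputs of $\Phi$ and auxiliary variables, such that:*

- *Every input accepted by $\Phi$ extends to an assignment satisfying $\varphi$.*
- *If an assignment violates at most an $\eta$ fraction of the clauses, then its restriction to the inputs is within relative Hamming distance $\eta/\beta$ of an accepted input.*

Dinur calls this an *assignment tester* and states it with binary constraints over a constant alphabet. Writing symbols in binary and each constraint as $O(1)$ clauses changes only the constants. By repeating literals, we assume that every clause has exactly three.

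## 3 Warm Up – Where Hallucination Gets Stuck

We first look at the natural candidate for an approximation scheme. It rests on a weighted form of the union bound in [DDH23].

**Observation 3.1.** *Let $F$ be a graph on at most $n$ vertices, with positive edge weights $w$ of total $W$, and let $K\ge1$. Let $\mathcal F$ contain each edge $e$ independently with probability $\min\{1,2nKw(e)/W\}$. With probability at least $1-e^{-n}$, every independent set $J$ of $\mathcal F$ satisfies $w(F[J])\le W/K$.*

*Proof.* A fixed set $J$ with $w(F[J])>W/K$ is independent in $\mathcal F$ with probability at most $e^{-2n}$. There are at most $2^n$ sets. ∎

We call $\mathcal F$ a *$K$-hallucination* of $(F,w)$. It has at most $2nK$ edges in expectation.

Suppose we commit to $P=\mathrm{MVC}(\mathcal F)$, which has at most $\tau(F)$ vertices. If the uncovered edges have a small maximal matching, adding its endpoints gives a near-optimal cover. However, a set of edges can be light and still contain a large matching. In an RS graph with $t\gg K$ and unit weights, the hallucination sees only a tiny part of each linear-size matching $M_a$. It therefore mistakes $V(M_a)$ for an almost independent set.

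We can store information in what the hallucination misses. Fix a $(\nu,r,t)$-RS graph and the code of Fact 2.3. A *table* is a sequence $X=(x_0,\dots,x_{t-1})$ of rows in $\{0,1\}^k$. Define a subgraph $F_X$, and a vertex set $S(a,x)$ for each index $a$ and each $x\in\{0,1\}^k$, by

$$F_X=\{e_{a,i}:\mathrm{Enc}(x_a)_i=0\},\qquad S(a,x)=V\big(\{e_{a,i}:\mathrm{Enc}(x)_i=1\}\big).$$

We think of $S(a,x)$ as the assertion that row $a$ equals $x$.

**Observation 3.2.** *If $x=x_a$, then $S(a,x)$ is independent in $F_X$. Otherwise, it spans a matching of $F_X$ with at least $\delta r$ edges.*

*Proof.* Since $S(a,x)\subseteq V(M_a)$, it spans no edge of another matching. So the edges of $F_X$ that it spans are exactly the $e_{a,i}$ with $\mathrm{Enc}(x)_i=1$ and $\mathrm{Enc}(x_a)_i=0$. Now apply Fact 2.3. ∎

The table has $tk=\Omega(tr)$ bits, although the graph has only $\nu$ vertices. Of course, $F_X$ also has large independent sets that assert nothing. If Bob's edges singled out one index $a$, he could announce it and Alice could reply with that row. We need a gadget that forces a well-formed assertion without fixing the index.

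## 4 The Hard Instance

The gadget must recognize assertions, and it must not be much larger than the RS graph. This calls for RS graphs with a short description.

**Definition 4.1.** A family of $(\nu,r,t)$-RS graphs, with each $t$ a power of two, is *explicit* if its members have circuits of size $\nu\cdot\mathrm{polylog}\,\nu$ for the following task. Given $a$ in binary and $c\in\{0,1\}^r$, output the indicator vector of $V(\{e_{a,i}:c_i=1\})$.

The next lemma gives a variant of the construction of Fischer et al. [FLN+02]. We defer its proof to Section 5.1.

**Lemma 4.2.** *There is an explicit family that contains, for every even $\ell\ge2$, an RS graph with $\nu=2(2\ell)^{16\ell+1}$, $r=\nu/8$ and $t=2^\ell$.*

Fix a member of any explicit family, with $r$ sufficiently large. Take two disjoint copies $U_1,U_2$ of its vertex set, and let $U=U_1\cup U_2$. Alice has a table $X=(x_a)$ and places $F_X$ on $U_1$. Bob has a table $Y=(y_a)$ and places $F_Y$ on $U_2$. The tables intersect if $x_a$ and $y_a$ intersect for some $a$.

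**The verifier.** Let $\Phi$ be a circuit whose inputs are an index $a$, two strings $x,y\in\{0,1\}^k$, and a bit $z_v$ for every $v\in U$. It accepts exactly when

- $x$ and $y$ intersect,
- $z$ restricted to $U_1$ is the indicator of $S(a,x)$, and
- $z$ restricted to $U_2$ is the indicator of $S(a,y)$.

This circuit is satisfiable and has $\log t+2k+2\nu\le4\nu$ inputs. By Fact 2.3 and Definition 4.1, it can be built with size $\nu\cdot\mathrm{polylog}\,\nu$.

Let $\varphi$ be the formula given by Fact 2.4, and let $m$ be its number of clauses. By repeating the whole list of clauses if necessary, we ensure $m\ge\nu$. Set $\lambda=\lceil m/\nu\rceil$, so that

$$m\le\nu\lambda\le2m\qquad\text{and}\qquad\lambda\le\mathrm{polylog}\,\nu.\tag{1}$$

Neither $\Phi$ nor $\varphi$ depends on the tables.

> **Construction 1.** The graph $H=H(X,Y)$.
>
> 1. For each clause of $\varphi$, create a triangle whose vertices are labeled by the three literals of the clause.
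> 2. For each $v\in U$, create a block $Z_v^+$ of $\lambda$ vertices labeled $z_v$, and a block $Z_v^-$ of $\lambda$ vertices labeled $\neg z_v$.
> 3. Join every two vertices whose labels are opposite literals.
> 4. (Alice) For each edge $uv$ of $F_X$, join all of $Z_u^+$ to all of $Z_v^+$.
> 5. (Bob) For each edge $uv$ of $F_Y$, join all of $Z_u^+$ to all of $Z_v^+$.

The graph has $N=3m+4\nu\lambda\le7\nu\lambda$ vertices. An independent set takes at most one vertex from each triangle, and it meets at most one block of each pair $Z_v^+,Z_v^-$. Its size is therefore at most $\alpha_0=m+2\nu\lambda$. Put $\tau_0=N-\alpha_0$.

## 5 The Analysis

We show that the bound $\alpha_0$ is attained when the tables intersect, and is missed by many vertices when they do not.

**Claim 5.1.** *If $X$ and $Y$ intersect, then $\tau(H)=\tau_0$.*

*Proof.* Choose $a$ such that $x_a$ and $y_a$ intersect. Let $z$ indicate $S(a,x_a)$ on $U_1$ and $S(a,y_a)$ on $U_2$. Then $\Phi$ accepts $(a,x_a,y_a,z)$, and this input extends to an assignment satisfying $\varphi$.

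Let $I$ consist of one vertex with a true label from each triangle, together with every block whose label is true. Then $|I|=\alpha_0$, and $I$ spans no edge from Steps 1 and 3.

For $v\in U_1$, the set $I$ contains $Z_v^+$ exactly when $v\in S(a,x_a)$. By Observation 3.2, $S(a,x_a)$ is independent in $F_X$, so $I$ spans no edge from Step 4. The same argument handles Step 5. ∎

**Claim 5.2.** *If $X$ and $Y$ do not intersect, then*
$$\tau(H)\ge\tau_0+\frac{\beta\delta}{56}\cdot\frac r\nu\cdot N.$$

*Proof.* Let $I$ be any independent set of $H$. Let $D_1$ be the number of triangles that $I$ misses. Call $v\in U$ *abandoned* if $I$ misses both $Z_v^+$ and $Z_v^-$, and let $D_2$ be the number of abandoned $v$. Then

$$|I|\le\alpha_0-(D_1+\lambda D_2).\tag{2}$$

By Step 3, no two vertices of $I$ have opposite labels. So some assignment $\sigma$ to the variables of $\varphi$ makes every label in $I$ true. It violates at most $D_1$ clauses. By Fact 2.4, there is an accepted input $(a,x,y,z^*)$ of $\Phi$ that disagrees with $\sigma$ on at most $4\nu D_1/(\beta m)$ input variables.

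The strings $x$ and $y$ intersect, whereas $x_a$ and $y_a$ do not. Hence $x\ne x_a$ or $y\ne y_a$. The two cases are symmetric, so assume $x\neq x_a$. By Observation 3.2, the set $S(a,x)\subseteq U_1$ spans a matching of $F_X$ with at least $\delta r$ edges.

By Step 4, each edge of this matching has an endpoint $u$ with $I\cap Z_u^+=\emptyset$. For this endpoint there are two possibilities.

- If $I$ also misses $Z_u^-$, then $u$ is abandoned.
- If $I$ meets $Z_u^-$, then $\sigma(z_u)=0$. But $z^*_u=1$, because $u\in S(a,x)$. So $\sigma$ and $z^*$ disagree at $u$.

Different edges of the matching give different endpoints. Therefore

$$\delta r\le D_2+\frac{4\nu D_1}{\beta m}.$$

Multiplying by $\lambda$, and using (1) and $\beta\le1$, gives

$$\delta r\lambda\le\lambda D_2+\frac{8D_1}{\beta}\le\frac8\beta\,(D_1+\lambda D_2).$$

By (2), $|I|\le\alpha_0-\beta\delta r\lambda/8$. The claim follows because $\lambda\ge N/(7\nu)$. ∎

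Next we turn this gap into lower bounds in the three models.

**Lemma 5.3.** *For every explicit family there is a constant $c$ with the following property. Take a member with parameters $(\nu,r,t)$ and sufficiently large $r$. Let $n\ge\nu\log^c\nu$ and $0<\varepsilon\le\beta\delta r/(112\nu)$. Then a $(1+\varepsilon)$-approximation on $n$-vertex graphs requires*

1. *$\Omega(tr)$ bits of communication;*
2. *$p\cdot s=\Omega(tr)$ in the streaming model;*
3. *$R$ CONGEST rounds with $R+1\ge tr/(\nu\cdot\mathrm{polylog}\,n)$, on graphs of diameter two.*

*Parts 1 and 2 hold for size estimation.*

*Proof.* By (1), we can choose $c$ so that $n\ge N+1$. Form $G$ from $H$ by adding $n-N-1$ isolated vertices, and then one vertex adjacent to all others. This graph has $n$ vertices and diameter two, and $\tau(G)=\tau(H)+1$.

If the tables intersect, Claim 5.1 and $\tau_0+1\le N$ give
$$(1+\varepsilon)\tau(G)\le\tau_0+1+\varepsilon N.$$
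If they do not, Claim 5.2 gives $\tau(G)\ge\tau_0+1+2\varepsilon N$. So any number in $[\tau(G),(1+\varepsilon)\tau(G)]$, such as the size of an approximate cover, reveals whether the tables intersect. The tables are arbitrary strings of $tk=\Omega(tr)$ bits. By Fact 2.2, computing such a number takes $\Omega(tr)$ bits of communication.

For part 1, give Alice the edges of Step 4 and give Bob all other edges. Each can construct their share without communication.

For part 2, put Alice's edges first in the stream. The parties simulate $p$ passes by sending the memory contents $2p-1$ times.

For part 3, Alice simulates the $2\nu\lambda$ vertices in the blocks $Z_v^\pm$ with $v\in U_1$. Bob simulates the rest. Every edge that depends on $X$ lies within Alice's side, and every edge that depends on $Y$ lies within Bob's side. So each party knows all the edges incident to its vertices.

An edge between the two sides joins one of Alice's vertices to a triangle vertex or to the universal vertex. Each triangle vertex is adjacent to at most one block. The number of crossing edges is therefore at most
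$$3m\lambda+2\nu\lambda\le5\nu\lambda^2.$$

The parties simulate $R$ rounds by exchanging the messages sent on these edges. Alice then reports how many of her vertices joined the cover. The total communication is $O((R+1)\nu\lambda^2\log n)$, and it must be $\Omega(tr)$. Part 3 follows from (1). ∎

**Theorem 1.1 (restated).** *For some constant $\varepsilon_0>0$, a $(1+\varepsilon_0)$-approximation requires communication and $p\cdot s$ at least $n^{1+\Omega(1/\log\log n)}$, even for size estimation. It requires $n^{\Omega(1/\log\log n)}$ CONGEST rounds, even at diameter two.*

*Proof.* Apply Lemma 5.3 to the family of Lemma 4.2. Since $r/\nu=1/8$, we may take $\varepsilon_0=\beta\delta/896$.

Given a large $n$, choose the largest even $\ell$ for which $\nu\log^c\nu\le n$. Increasing $\ell$ by two multiplies $\nu$ by $O(\ell^{32})$, so $\nu\ge n/\mathrm{polylog}\,n$. Since $\log\nu=\Theta(\ell\log\ell)$, we have $\ell=\Theta(\log n/\log\log n)$.

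Thus $t=2^\ell=n^{\Theta(1/\log\log n)}$ and $tr=t\nu/8$. Any polylogarithmic factor is $t^{o(1)}$, so all three bounds follow. ∎

### 5.1 Proof of Lemma 4.2

**Directions.** Greedily choose words in $\{1,\dots,16\}^\ell$ so that any two agree in fewer than $\ell/2$ positions. Each choice rules out at most $\binom{\ell}{\ell/2}16^{\ell/2}\le8^\ell$ words. We can therefore choose $t=2^\ell$ of them.

Replace each symbol by the corresponding unit vector of length $16$. With $d=16\ell$, this gives vectors $g_0,\dots,g_{t-1}\in\{0,1\}^d$ satisfying

$$\langle g_a,g_a\rangle=\ell,\qquad0\le\langle g_a,g_b\rangle<\ell/2\quad(a\ne b).$$

**The graph.** Let $q=2\ell$. The graph is bipartite, and each side is a copy of $\mathbb Z_q\times\mathbb Z_q^d$. Hence $\nu=2q^{d+1}$.

For each $j\in\{0,\dots,\ell/2-1\}$ and $u\in\mathbb Z_q^d$, the set $M_a$ contains the edge between

$$\big(j-\langle g_a,u\rangle,\ u\big)\ \text{on the left}\qquad\text{and}\qquad\big(j-\langle g_a,u\rangle,\ u+g_a\big)\ \text{on the right}.$$

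Either endpoint determines $(j,u)$. So $M_a$ is a matching, and its size is $r=(\ell/2)q^d=\nu/8$.

**The matchings are induced.** Define the *$a$-level* of a vertex $(\xi,u)$ as $\xi+\langle g_a,u\rangle \bmod q$. The left endpoints of $M_a$ have $a$-levels in $[0,\ell/2)$. Its right endpoints have $a$-levels in $[\ell,3\ell/2)$.

Along an edge of $M_b$ with $b\ne a$, the $a$-level increases by $\langle g_a,g_b\rangle<\ell/2$ from left to right. If the left endpoint is in $V(M_a)$, the right endpoint therefore has $a$-level in $[0,\ell)$ and is not in $V(M_a)$. This also shows that the matchings are edge-disjoint.

**The circuit.** The input is $a$ together with bits $c_{j,u}$. First obtain $g_a$ from a hardwired table, using $2^\ell\,\mathrm{poly}(\ell)$ gates.

For each left vertex $(\xi,u)$, compute its $a$-level $j$. Output $c_{j,u}$ if $j<\ell/2$, and $0$ otherwise. Since $u$ is fixed for this vertex, this is a selection among $\ell/2$ input bits and takes $\mathrm{poly}(\ell)$ gates.

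The array of right outputs is the array of left outputs translated by $(0,g_a)$. Compute it in $d$ layers, where layer $i$ shifts the array by one step in coordinate $i$ of $u$ if the $i$-th bit of $g_a$ is $1$. Each layer has $O(\nu)$ gates.

Since $\ell\le\log\nu$, the total size is $\nu\cdot\mathrm{polylog}\,\nu$. ∎

## 6 Working with Smaller $\varepsilon$

Lemma 5.3 applies to any explicit family. If the matchings may be slightly sublinear, we can use the original graphs of Ruzsa and Szemerédi [RS78], which have linearly many of them.

**Theorem 1.2 (restated).** *For some constant $C$ and $\varepsilon=2^{-C\sqrt{\log n}}$, a $(1+\varepsilon)$-approximation requires communication and $p\cdot s$ at least $n^2/2^{O(\sqrt{\log n})}$, and at least $n/2^{O(\sqrt{\log n})}$ CONGEST rounds.*

*Proof.* Let $t$ be a power of two. By Behrend's theorem [Beh46], there is a set $A\subseteq\{1,\dots,t\}$ of size $r\ge t/2^{O(\sqrt{\log t})}$ with no nontrivial three-term arithmetic progression.

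Take left and right copies of $\{0,\dots,3t-1\}$, so that $\nu=6t$. For $0\le a<t$, let $M_a$ join $a+b$ on the left to $a+2b$ on the right, for every $b\in A$.

Suppose that the edge $(a'+b',a'+2b')$ has both endpoints in $V(M_a)$. Then $a'+b'=a+b_1$ and $a'+2b'=a+2b_2$ for some $b_1,b_2\in A$. Subtracting gives $b'+b_1=2b_2$. Hence $b'=b_1=b_2$ and $a'=a$, so this is a $(6t,r,t)$-RS graph.

The family is explicit. A circuit wires the input bit for $b\in A$ to left position $b$ and right position $2b$. It then shifts both arrays by $a$, using one layer of $O(t)$ gates for each bit of $a$.

Choose $t$ as large as Lemma 5.3 permits, so that $t\ge n/\mathrm{polylog}\,n$. Then $r/\nu\ge2^{-O(\sqrt{\log n})}$ and $tr\ge n^2/2^{O(\sqrt{\log n})}$. For a sufficiently large $C$, the lemma gives the theorem. ∎

## 7 Tightness up to Ruzsa–Szemerédi Density

We return to the algorithm of Section 3 and show that RS graphs are its only obstacle. Set

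$$t=\mathrm{RS}(n,\varepsilon^2/64),\qquad K=32(t+1),\qquad L=\lceil\log n\rceil,\qquad T=KL,\qquad b=\lceil2/\varepsilon\rceil.$$

We assume that $G$ has an edge. The first two steps of the algorithm reduce the number of vertices to $O(\tau(G)/\varepsilon)$.

> **Algorithm 1.** Hallucinate, commit and repair.
>
> 1. Greedily find a maximal matching. Let $\mu$ be its size and $Q$ its set of endpoints.
> 2. Scan the edges again. On seeing $uv$ with $u\in Q$ and $v\notin Q$, assign $v$ to $u$ if $v$ is unassigned and $u$ has fewer than $b$ assigned vertices.
> 3. Let $P_0$ contain the vertices of $Q$ with $b$ assigned vertices. Let $V'$ consist of $Q\setminus P_0$ and all assigned vertices. Give each edge of $G'=G[V']$ weight $1$.
> 4. Repeat up to $T$ times:
>    - Draw a $K$-hallucination $\mathcal G$ of $G'$ with the current weights.
>    - Let $P=\mathrm{MVC}(\mathcal G)$ and $J=V'\setminus P$. Find a maximal matching $M$ of $G'[J]$.
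>    - If $|M|\le\varepsilon\mu/4$, return $P_0\cup P\cup V(M)$. Otherwise, double the weight of every edge of $G'[J]$.

**Claim 7.1.** *We have $|V'|\le8\mu/\varepsilon$. Moreover, suppose that $P\subseteq V'$ has $|P|\le\tau(G')$, and that $M$ is a maximal matching of $G'[V'\setminus P]$ with $|M|\le\varepsilon\mu/4$. Then $P_0\cup P\cup V(M)$ is a vertex cover of $G$ of size at most $(1+\varepsilon)\tau(G)$.*

*Proof.* First, $|V'|\le2\mu(b+1)\le8\mu/\varepsilon$.

An edge not covered by $P_0$ has an endpoint in $Q\setminus P_0$. Its other endpoint is either in $Q\setminus P_0$ or was assigned in Step 2. So the edge belongs to $G'$, and it is covered by $P\cup V(M)$.

Let $\mathrm{OPT}$ be a minimum cover of $G$. For each $u\in P_0\setminus\mathrm{OPT}$, all $b$ vertices assigned to $u$ lie in $\mathrm{OPT}$. These sets are disjoint, so $|P_0\setminus\mathrm{OPT}|\le\tau(G)/b$. The set $\mathrm{OPT}\cap V'$ covers $G'$ and is disjoint from $P_0$. Hence
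$$|P_0|+\tau(G')\le(1+\varepsilon/2)\tau(G).$$
Finally, $|V(M)|\le\varepsilon\mu/2\le\varepsilon\tau(G)/2$. ∎

Consider a weighted graph $F$ on $V'$. Call $J\subseteq V'$ *deceptive* if $F[J]$ carries at most a $1/K$ fraction of the total weight, yet has a matching with more than $\varepsilon\mu/4$ edges.

**Lemma 7.2.** *Start with unit weights on $F$. Repeatedly choose a deceptive set $J$ and double the weights in $F[J]$. This process cannot run for $T$ steps.*

*Proof.* Suppose it does, with sets $J_1,\dots,J_T$ and corresponding matchings $M_1,\dots,M_T$. The final total weight is at most
$$n^2(1+1/K)^T\le n^2e^L\le2^{4L}.$$
So every edge lies inside at most $4L$ of the sets $J_i$.

Select each index independently with probability $1/(16L)$. For a selected $i$, call an edge of $M_i$ *private* if it lies inside no other selected $J_j$. Given that $i$ is selected, each edge of $M_i$ fails to be private with probability at most $1/4$. By Markov's inequality, with probability at least $1/2$, at least half of $M_i$ is private.

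For some selection, therefore, at least $T/(32L)=t+1$ selected indices each have more than $\varepsilon\mu/8$ private edges. Keep exactly $\lceil\varepsilon\mu/8\rceil$ private edges for each such index.

The kept edges for $i$ lie inside $J_i$, and no kept edge for another index does. They thus form an RS graph on $V'$ with at least $t+1$ matchings. By Claim 7.1, each has size at least $\varepsilon^2|V'|/64$. This contradicts the definition of $t$. ∎

**Theorem 1.3 (restated).** *With probability $1-o(1)$, a $(1+\varepsilon)$-approximate cover can be found in $O(t\log n)$ passes with $O(nt\log n)$ bits of memory, or with $O(nt\log n)$ bits of two-party communication.*

*Proof.* Since $t\le n^2$, we have $T=O(n^2\log n)$. By Observation 3.1 and a Chernoff bound, with probability $1-o(1)$ every hallucination satisfies that observation and has at most $4nK$ edges. We abort if a hallucination is larger, and assume from now on that both properties hold.

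*Streaming.* In every iteration of Algorithm 1 that does not return, $J$ is deceptive. By Lemma 7.2, some iteration returns. Since $\mathcal G\subseteq G'$, we have $|P|\le\tau(G')$, and Claim 7.1 applies.

Each iteration takes three passes: one to total the weights, one to sample, and one to find $M$. The weight of an edge can be computed from the earlier sets $J$, which occupy $nT$ bits. The current hallucination occupies $O(nK\log n)$ bits, and exhaustive search finds its minimum cover within that space.

*Communication.* The parties run Steps 1–3 with $O(n\log n)$ bits, so that both know $\mu$, $P_0$ and $V'$. Let $G'_A$ and $G'_B$ be their shares of $G'$.

On her own, Alice runs the process of Lemma 7.2 on $G'_A$ until no deceptive set remains. She sends Bob one $K$-hallucination $\mathcal G_A$ for the final weights. Bob replies with $P=\mathrm{MVC}(\mathcal G_A\cup G'_B)$, which has at most $\tau(G')$ vertices.

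The set $J=V'\setminus P$ spans none of Bob's edges. By Observation 3.1, it carries at most a $1/K$ fraction of Alice's weight. As $J$ is not deceptive, a maximal matching $M$ of $G'_A[J]=G'[J]$ has at most $\varepsilon\mu/4$ edges.

Alice outputs $P_0\cup P\cup V(M)$, and Claim 7.1 applies again. The total communication is $O(nK\log n)=O(nt\log n)$ bits. ∎
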